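# Permutation stability does not imply Hilbert–Schmidt stability, and neither is a commensurability invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a 2-generated amenable group $G$ that is stable in permutations but not Hilbert–Schmidt stable. No proper finite-index subgroup of $G$ is stable in permutations, and neither is $G\times\mathbb Z/2$, $G\times\mathbb Z$ or $G\times G$. We also construct a finitely generated amenable Hilbert–Schmidt stable group with a subgroup and an overgroup, both of index two, that are not Hilbert–Schmidt stable.

## 1. Introduction

Give $\mathrm{Sym}(n)$ the normalized Hamming metric $d$. A finitely generated group $\Gamma$ is *P-stable* if, whenever maps $\varphi_j:\Gamma\to\mathrm{Sym}(n_j)$ satisfy $d(\varphi_j(gh),\varphi_j(g)\varphi_j(h))\to0$ for all $g,h$, there are homomorphisms $\psi_j:\Gamma\to\mathrm{Sym}(n_j)$ with $d(\varphi_j(g),\psi_j(g))\to0$ for all $g$. Using $\mathrm U(n)$ with the normalized Hilbert–Schmidt norm $\|\cdot\|_2$ instead defines *HS-stability*.

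We settle three basic questions about these notions. To my knowledge all three were open.

**1. Does P-stability imply HS-stability?** The converse fails. The group $F_2\times\mathbb Z$ is HS-stable (Hadwin–Shulman [HS]) but not P-stable (Ioana [I]), and Eckhardt–Shulman [ES] found an amenable example. Levit–Vigdorovich [LV] discuss the comparison of the two notions. Eckhardt [E] found the first residually finite amenable groups that are not HS-stable. The diagonal products shown to be P-stable in [LeLu, Br, AL] belong to families shown to be HS-stable in [DLV].

**2. Does stability pass to finite-index subgroups or overgroups?** Lazarovich–Levit [LaLe] point out that this is unclear for finite-index subgroups of P-stable groups; see also [AP, §7]. The known results are positive and concern special classes. Virtually polycyclic groups [BLT] and finitely generated virtually free groups [LaLe] are P-stable, and finitely generated virtually nilpotent groups are HS-stable [LV].

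**3. Is a direct product of amenable P-stable groups P-stable?** Becker–Lubotzky–Thom [BLT] asked this without the amenability assumption. Ioana's counterexamples [I] use property $(\tau)$ and have a non-amenable factor. For HS-stability, the answer is positive as soon as one factor is amenable [IS, Corollary D].

All three answers are negative.

**Theorem A.** There is a 2-generated, (locally finite)-by-$\mathbb Z$, P-stable group $G$ with the following properties.

- **(a)** No finite-index subgroup of $G$, including $G$ itself, is HS-stable.
- **(b)** No proper finite-index subgroup of $G$ is P-stable.
- **(c)** If $H$ is a finitely generated group with a nontrivial finite quotient, then $G\times H$ is not P-stable. This applies to every nontrivial finite group, to $\mathbb Z$, and to $G$.

**Theorem B.** There is a finitely generated, (locally finite)-by-$\mathbb Z$, HS-stable group with a subgroup of index two and an overgroup of index two, neither of which is HS-stable.

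We do not address the versions of these questions for finitely presented groups.

**Method.** The starting point is Bradford's paper [Br]; see also [DLV]. Bradford uses diagonal products of alternating groups of prime degree that map onto $C_3\wr\mathbb Z$. Their finite quotients can be prescribed almost independently of their local structure, and their stability can still be verified with invariant random subgroups. He uses this discrepancy to make stability quantitatively poor.

We use it to make stability fail outright in neighbouring settings. Our $G$ is also a diagonal product of alternating groups of prime degree mapping onto $C_3\wr\mathbb Z$. We put in enough alternating quotients to approximate all invariant random subgroups, and exclude all other new finite quotients. Products of alternating groups turn out to be too restrictive to give the approximations needed in (a)–(c).

## 2. Background

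An *invariant random subgroup* (IRS) of $\Gamma$ is a conjugation-invariant Borel probability measure on the space of subgroups of $\Gamma$. The IRSs form a compact metrizable convex set $\mathrm{IRS}(\Gamma)$ whose extreme points are the ergodic ones. By taking preimages, we regard an IRS of a quotient of $\Gamma$ as an IRS of $\Gamma$.

For a finite $\Gamma$-set $X$, let $\mu_X$ be the law of the stabilizer of a uniformly random point. An IRS is *co-sofic in $\Gamma$* if it is a limit of such measures. The co-sofic IRSs form a closed convex set.

A *trace* is a conjugation-invariant positive definite function $\tau$ with $\tau(1)=1$. A *character* is an extreme trace. A *finite-dimensional trace* is the normalized trace of a finite-dimensional unitary representation.

We use the following results.

- **(F1)** A finitely generated amenable group is P-stable if and only if all its IRSs are co-sofic in it [BLT, Theorem 1.3(ii)].
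- **(F2)** If $\Gamma$ is P-stable, every IRS of an amenable quotient of $\Gamma$ is co-sofic in $\Gamma$. Indeed, such an IRS is co-sofic in a free group covering $\Gamma$ [BLT, §6], so [BLT, Theorem 1.3(i)] applies.
- **(F3)** Finitely generated virtually free groups are P-stable [LaLe, Theorem A].
- **(F4)** An amenable group is HS-stable if and only if every trace, or equivalently every character, is a pointwise limit of finite-dimensional traces [HS, Theorem 4].
- **(F5)** (Jordan.) For each $m$, a primitive permutation group of sufficiently large finite degree that contains a nontrivial element moving at most $m$ points contains the alternating group [DM, Theorems 5.3A, 5.4A].
- **(F6)** (Selberg.) A finitely generated subgroup of $\mathrm{GL}_n(\mathbb C)$ is virtually torsion-free.

Wreath products $T\wr\Lambda=T^{(\Lambda)}\rtimes\Lambda$ are restricted, with $(gfg^{-1})(x)=f(g^{-1}x)$. A group is *ICC* if all its nontrivial conjugacy classes are infinite. If $T\ne1$ and $\Lambda$ is infinite, then $T\wr\Lambda$ is ICC.

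## 3. Virtually free covers

Let $F$ be free on $s,t$, and fix a metric $\mathrm{dist}$ for the topology of $\mathrm{IRS}(F)$. A *marked group* is a quotient of $F$. The symbol $\twoheadrightarrow$ denotes an epimorphism respecting $s$ and $t$. Put $s_i=t^{-i}st^i$, and define the *height* $h:F\to\mathbb Z$ by $h(s)=0$, $h(t)=1$.

A marked group $\Delta$ is *of lamplighter type* if $h$ factors through $\Delta$ and its kernel in $\Delta$ is infinite and locally finite. Such a group is amenable and not virtually cyclic, so it is one-ended by Stallings' theorem.

We use the standard HNN approximations of $\Delta$ (compare [BS, OOS]). For $R\ge1$, consider the finite subgroups $B=\langle s_0,\dots,s_R\rangle$ and $C=\langle s_0,\dots,s_{R-1}\rangle$ of $\Delta$. Let $\theta:C\to B$ be given by $\theta(c)=t^{-1}ct$, and set
$$V_R(\Delta)=\langle B,t\mid t^{-1}ct=\theta(c)\ \ (c\in C)\rangle .$$

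This is the quotient of $F$ by those relations of $\Delta$ that are words in $s_0,\dots,s_R$. Thus $V_R(\Delta)\twoheadrightarrow\Delta$. Every relation of $\Delta$ is conjugate to a word in $s_0,s_1,\dots$, so it holds in $V_R(\Delta)$ for all large $R$.

We have $C\neq B$, since otherwise $t$ would normalize $B$ and the kernel of $h$ in $\Delta$ would be finite. Hence $V_R(\Delta)$ is virtually free and non-amenable. In particular it is finitely presented and residually finite.

If $\Delta$ is ICC, there is $g_0\in V_R(\Delta)$ with
$$C\cap g_0Cg_0^{-1}=1. \tag{1}$$
To see this, note that for $c,c'\in C\setminus\{1\}$ the set $\{g\in\Delta:gcg^{-1}=c'\}$ is empty or a coset of an infinite-index subgroup. By B. H. Neumann's covering lemma, these finitely many sets do not cover $\Delta$. Lift any element outside them.

**In Sections 4 and 5, $\Delta$ is ICC and of lamplighter type, $V=V_R(\Delta)$, and $g_0$ satisfies (1).**

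## 4. Approximation by alternating actions

Let $\mathcal K(V)\subseteq\mathrm{IRS}(F)$ be the set of limits of sequences $\mu_{X_j}$, where the $X_j$ are transitive finite $V$-sets and $|X_j|\to\infty$. It is nonempty, since $V$ has arbitrarily large finite quotients.

**Lemma 1.** Let $\mu\in\mathcal K(V)$, let $\varepsilon>0$, and let $\Phi\subseteq V\setminus\{1\}$ be finite. There are $V$-sets $Y$ of arbitrarily large prime cardinality such that:

- the image of $V$ in $\mathrm{Sym}(Y)$ is $\mathrm{Alt}(Y)$;
- $\mathrm{dist}(\mu_Y,\mu)<\varepsilon$;
- every element of $\Phi$ acts nontrivially.

*Proof.* **Step 1: joins.** We use a version of Higman's composition of coset diagrams. Let $X_1,\dots,X_k$ be transitive finite $V$-sets, with points $x_i\in X_i$ that all have the same stabilizer in $C$. On $\bigsqcup X_i$, let $\sigma$ send $cx_i$ to $cx_{i+1}$ for $c\in C$ and $i\in\mathbb Z/k$, and fix all other points.

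The permutation $\sigma$ commutes with $C$. So keeping the action of $B$ and replacing $t$ by $\sigma t$ defines a new $V$-set, the *join*. At most $|C|$ arrows $y\to ty$ are changed in each piece.

The join is transitive. Indeed, let $W$ be an invariant subset. The unchanged arrows in $X_i$ neither enter nor leave $W$. The removed arrows in $X_i$ go from $\theta(C)t^{-1}x_i$ to $Cx_i$, and each of these two sets lies in one $B$-orbit. So the removed arrows all enter $W$, all leave $W$, or all do neither. The original $t$ permutes the finite set $X_i$, so equally many arrows enter and leave $W\cap X_i$. Hence none do, and $W\cap X_i$ is $\emptyset$ or $X_i$. The new arrows connect consecutive pieces, which proves transitivity.

**Step 2: a connector.** Take a finite quotient $Q$ of $V$ into which $C\cup g_0Cg_0^{-1}$ injects. For $C'\le C$, the points $C'$ and $g_0C'$ of $Q/C'$ have $C$-stabilizers $C'$ and $1$ respectively, by (1). Join the sets $Q/C'$, for all $C'\le C$, at the points $g_0C'$. The result is a transitive $V$-set $U$ in which every subgroup of $C$ occurs as a $C$-stabilizer.

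Any transitive finite $V$-set $X$ can therefore be joined with $U$. The result, denoted $X^+$, is transitive and has a $C$-fixed point.

**Step 3: the pieces.** Convergence of IRSs is determined by the intersections of subgroups with finite balls of $F$. Consequently, changing $t$ at a proportion $\eta$ of the points of an action, or adjoining a proportion $\eta$ of new points, changes its IRS by an amount that tends to $0$ with $\eta$, uniformly in the action.

Choose transitive $X_j$ with $\mu_{X_j}\to\mu$ and $|X_j|\to\infty$. Then $\mu_{X_j^+}\to\mu$. Fix a large $j$, put $Z=X_j^+$ and $q=|Z|$, and let $o\in Z$ be fixed by $C$.

Let $V$ act on the infinite chain $Z\times\mathbb Z$ as follows. The group $B$ acts on the first coordinate. We set $t(y,i)=(ty,i+1)$ if $ty=o$, and $t(y,i)=(ty,i)$ otherwise. The image of this action lies in the amenable group $\mathbb Z^q\rtimes\mathrm{Sym}(q)$. So some $w\in V\setminus\{1\}$ acts trivially on the chain.

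Choose a finite quotient $Q'$ of $V$ in which every $v\in\Phi\cup\{w\}$ survives, and with $|Q'|>(|C|+1)|v|$ for every such $v$. Here $|v|$ is word length in $s,t$. Let $Z'=(Q')^+$, using the regular action on $Q'$. Choose $r\ge1$ with $2|Z'|+r\equiv1\pmod{2q}$. Then $r$ is odd.

**Step 4: the action.** Let $Y_N$ be the join, at $C$-fixed points, of $2N$ consecutive copies of $(Z,o)$, two copies of $Z'$, and $r$ one-point sets.

Before joining, every element of $V$ acts evenly, since the nontrivial pieces come in pairs. The permutation $\sigma$ is a cycle of odd length $2N+2+r$. So $V$ acts on $Y_N$ by even permutations.

By Dirichlet's theorem, $|Y_N|=2qN+2|Z'|+r$ is prime for infinitely many $N$. For these $N$ the action is primitive, being transitive of prime degree.

In a copy of $Q'$, at most $|C|+1$ original arrows have been changed. For $v\in\Phi\cup\{w\}$, at most $(|C|+1)|v|$ starting points in $Q'$ have a path labelled $v$ using one of these arrows. Thus $v$ acts nontrivially on $Y_N$.

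On the other hand, comparison with the infinite chain shows that $w$ fixes the $i$-th copy of $Z$ pointwise whenever $|w|<i\le 2N-|w|$. So $w$ moves at most $2|w|q+2|Z'|+r$ points, a bound independent of $N$. By (F5), the image of $V$ is $\mathrm{Alt}(Y_N)$ whenever $|Y_N|$ is a sufficiently large prime.

Finally, $Y_N$ arises from $2N$ disjoint copies of $Z$ by adjoining boundedly many points and changing $t$ at a proportion of points tending to $1/q$. If $j$ was chosen large enough, then $\mathrm{dist}(\mu_{Y_N},\mu)<\varepsilon$ for all large $N$. ∎

## 5. Lifting to wreath products

Adding alternating direct factors to $\Delta$ destroys the ICC property. The next lemma restores it without creating finite quotients. Its use of sparse supports follows the Neumann–Neumann embedding [NN]. A finite group is *quasisimple* if it is perfect and is simple modulo its centre.

**Lemma 2.** Let $V\twoheadrightarrow\Lambda\twoheadrightarrow\Delta$, with $\Lambda$ of lamplighter type. Suppose that $C\cup g_0Cg_0^{-1}\subseteq V$ injects into a finite quotient $Q$ of $\Lambda$. Then, for every finite quasisimple group $T$, the map $V\to\Lambda$ lifts to an epimorphism $V\to T\wr\Lambda$.

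*Proof.* The group $B$ embeds in $\Lambda$, because it embeds in $\Delta$.

**Step 1: cycles.** Let $\mathcal G$ be the graph with vertex set $\Lambda/B$ and edge set $\Lambda/C$, where $gC$ goes from $gB$ to $gtB$. It is connected and locally finite, and $\Lambda$ acts properly and cocompactly. So $\mathcal G$ has one end. Each vertex has $[B:C]\ge2$ outgoing edges and equally many incoming edges, and each edge raises height by one.

A nonempty finite set of vertices has at least four boundary edges: two leave a highest vertex and two enter a lowest one. As $\mathcal G$ has one end, deleting two edges cannot disconnect it.

Let $e_0$ be the edge $C$. Choose a cycle starting with $e_0$. For each of its other edges, choose a cycle starting with $e_0$ that avoids that edge. This gives a finite family of cycles, without repeated edges, whose only common edge is $e_0$. Let $\ell$ bound their lengths. Every edge $gC$ on these cycles has $|h(g)|\le\ell$.

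**Step 2: the lift.** List $T\setminus\{1\}$ as $a_1,\dots,a_k$, with $a_1,a_2$ noncentral. In $\Lambda$ put
$$\delta_1=1,\qquad \delta_2=t^{j|Q|}g_0^{-1},\qquad \delta_i=t^{(2i-3)M}\quad(3\le i\le k),$$
where $j$ is so large that $M:=h(\delta_2)>2\ell$. The heights of the $\delta_i$ are $0,M,3M,5M,\dots$.

Let $\Sigma=\bigcup_iC\delta_i$. Comparing heights, and then passing to $Q$ and using (1), gives
$$\Sigma\cap\delta_2^{-1}\Sigma=C\cap\delta_2^{-1}C\delta_2=\{1\}. \tag{2}$$

Let $f\in T^{(\Lambda)}$ equal $a_i$ on $C\delta_i$, and $1$ off $\Sigma$. It commutes with $C$. Hence $b\mapsto b$ for $b\in B$ and $t\mapsto ft$ define a homomorphism $V\to T\wr\Lambda$ lifting the given map. Let $W$ be its image and let $D=W\cap T^{(\Lambda)}$. We must show that $D=T^{(\Lambda)}$.

Let $\gamma$ be one of our cycles, traversing edges $g_1C,\dots,g_lC$ with signs $\epsilon_1,\dots,\epsilon_l$. It is spelled by a word in $B$ and $t^{\pm1}$ that is trivial in $\Lambda$. Substituting $ft$ for $t$ in this word gives
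$$d_\gamma=\prod_{u=1}^l(g_ufg_u^{-1})^{\epsilon_u}\in D.$$

As $gC$ runs over the edges of our cycles and $i$ varies, the sets $gC\delta_i$ are pairwise disjoint, because $M>2\ell$. Therefore
$$d_\gamma(\delta_i)=a_i\ \text{ for all }\gamma,i,\qquad\quad \bigcap_\gamma\operatorname{supp}d_\gamma=\Sigma. \tag{3}$$

**Step 3: surjectivity.** Let $D_x\le T$ be the projection of $D$ to the coordinate $x$. Since $W$ normalizes $D$ and maps onto $\Lambda$, the groups $D_x$ are conjugate in $T$. By (3), they meet every conjugacy class of $T$. A finite group is not the union of the conjugates of a proper subgroup, so $D_x=T$ for all $x$.

Call a pair $(S,x)$, with $x\in S\subseteq\Lambda$, *good* if some $d\in D$ is supported in $S$ and has $d(x)$ noncentral. Conjugation by $W$ shows that left translates of good pairs are good.

Suppose $(S,x)$ and $(S',x)$ are good, with witnesses $d,d'$. Since $D_x=T$ and $T$ is quasisimple, we can conjugate $d'$ within $D$ so that $[d(x),d'(x)]$ is noncentral. Then $[d,d']$ shows that $(S\cap S',x)$ is good.

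By (3), the pairs $(\Sigma,1)$ and $(\Sigma,\delta_2)$ are good. By (2), so is $(\{1\},1)$. A noncentral element normally generates $T$, and $D_1=T$. So $D$ contains the copy of $T$ at the coordinate $1$, and hence all of $T^{(\Lambda)}$. ∎

## 6. The group $G$

For $n\ge1$, put $k=(n+2)!$, choose a prime $p\equiv1\pmod k$, and let $T_n=\mathrm{SL}_k(\mathbb F_p)$. This group is quasisimple, with cyclic centre of order $(n+2)!$.

Start with $V_0=F$ and $\Delta_1=C_3\wr\mathbb Z$, marked by a lamp $s$ and the shift $t$. At stage $n\ge1$ we have $V_{n-1}\twoheadrightarrow\Delta_n$, where $V_{n-1}$ is finitely presented and $\Delta_n$ is ICC and of lamplighter type. We make three choices.

**(i) A virtually free cover.** Choose $V_n=V_R(\Delta_n)$, with $R\ge n$ so large that $V_{n-1}\twoheadrightarrow V_n$ and every epimorphism from $V_n$ to a group of order at most $n$ factors through $\Delta_n$.

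Both conditions only require finitely many relations of $\Delta_n$ to hold in $V_n$. For the second, $F$ has finitely many normal subgroups of index at most $n$. For each one that does not contain $\ker(F\to\Delta_n)$, impose a relation of $\Delta_n$ lying outside it.

**(ii) Alternating quotients.** Choose a finite $\frac1{2n}$-dense subset of $\mathcal K(V_n)$, and apply Lemma 1 successively to its members. We obtain $V_n$-sets $Y_{n,1},\dots,Y_{n,k_n}$, of prime cardinalities at least $n+4$, such that
$$\text{every }\mu\in\mathcal K(V_n)\text{ is within }1/n\text{ of some }\mu_{Y_{n,i}}. \tag{4}$$

In the $i$-th application, choose $\Phi$ so that $C\cup g_0Cg_0^{-1}$ injects into $\mathrm{Alt}(Y_{n,i})$. Also include in $\Phi$ a nontrivial element of the kernel of
$$V_n\to\Delta_n\times\prod_{j<i}\mathrm{Alt}(Y_{n,j}).$$
Such an element exists because $V_n$ is not amenable. By simplicity, this kernel then maps onto $\mathrm{Alt}(Y_{n,i})$. Hence $V_n$ maps onto
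$$\Lambda_n=\Delta_n\times A_n,\qquad\text{where } A_n=\prod_i\mathrm{Alt}(Y_{n,i}).$$
With this marking, $\Lambda_n$ is of lamplighter type.

**(iii) A wreath product.** By Lemma 2, lift this map to an epimorphism $V_n\to\Delta_{n+1}:=T_n\wr\Lambda_n$. With the resulting marking, $\Delta_{n+1}$ is ICC and of lamplighter type. The induction continues.

Let $G$ be the direct limit of $V_1\twoheadrightarrow V_2\twoheadrightarrow\cdots$. Each $V_m$ covers each $\Delta_n$ as a marked group, so
$$V_n\twoheadrightarrow G\twoheadrightarrow\Delta_{n+1}\twoheadrightarrow\Lambda_n\twoheadrightarrow\Delta_n\qquad\text{for all }n.$$
In particular, every $Y_{n,i}$ is a $G$-set. The subgroup $\langle s_0,\dots,s_n\rangle$ is finite in $V_n$, and hence in $G$. So the kernel of $h$ in $G$ is locally finite, and $G$ is amenable.

**Proposition 3.** $G$ is P-stable.

*Proof.* By (F1) and the Krein–Milman theorem, it suffices to show that every ergodic $\mu\in\mathrm{IRS}(G)$ is co-sofic in $G$.

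Fix $n$. By (F2) and (F3), $\mu$ lies in the closed convex hull of the measures $\mu_X$, with $X$ a transitive finite $V_n$-set. It is an extreme point of $\mathrm{IRS}(V_n)$. By Milman's converse to the Krein–Milman theorem, $\mu=\lim\mu_{X_j}$ for some transitive finite $V_n$-sets $X_j$.

If the sizes $|X_j|$ have a bounded subsequence, then $\mu=\mu_X$ for one finite $V_n$-set $X$. All its stabilizers contain $\ker(V_n\to G)$, so $X$ is a $G$-set and we are done.

If this happens for no $n$, then $\mu\in\mathcal K(V_n)$ for every $n$. By (4), $\mu$ is then a limit of IRSs of the finite $G$-sets $Y_{n,i}$. ∎

Applied to the point mass at the trivial subgroup, this argument shows that $G$ embeds in $\prod_{n,i}\mathrm{Alt}(Y_{n,i})$. So $G$ is the diagonal product of these marked alternating groups.

## 7. Proof of Theorem A

### Finite-dimensional representations

Killing the base groups of the successive wreath products gives epimorphisms
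$$\Lambda_n\twoheadrightarrow P_n:=\Delta_1\times A_1\times\dots\times A_n .$$
Let $K_n=\ker(G\to P_n)$. These groups decrease with $n$. They lie in $\ker h$, so they are locally finite.

**Lemma 4.** Every finite-index subgroup $H\le G$ contains some $K_n$. If $K_n\le H$ and $\pi$ is a finite-dimensional unitary representation of $H$, then:

1. $\pi(K_n)$ is a finite, possibly empty, direct product of alternating groups of degree at least $n+5$;
2. for $x\in K_n$ and $g\in G$, the elements $\pi(x)$ and $\pi(gxg^{-1})$ are conjugate in $\pi(K_n)$.

*Proof.* A homomorphism from $T_m\wr\Lambda_m$ to a finite group kills some $\lambda\ne1$ in $\Lambda_m$. It therefore identifies two commuting copies of $T_m$. Since $T_m$ is perfect, it kills the base group. By induction, every finite quotient of $\Delta_{m+1}$ factors through $P_m$. By (i), every finite quotient of $G$ factors through some $\Delta_{m+1}$. This proves the first assertion.

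By (F6), some finite-index subgroup of $H$ has torsion-free image under $\pi$. This subgroup contains $K_m$ for some $m>n$. As $K_m$ is a torsion group, $\pi(K_m)=1$. Both (1) and (2) follow because $K_n/K_m=A_{n+1}\times\dots\times A_m$ is a direct factor of $G/K_m$. ∎

**Lemma 5.** Let $d\ge5$, $N\ge1$ and $1\le m\le d-2$, and put $c=(2d+2N)!$. Let $P$ be a finite direct product of alternating groups of degree at least $d$, and let $z\in P$ satisfy $z^N=1$. Then
$$z=u_1^m\cdots u_c^m,$$
where each $u_i$ is a product of $c$ elements of the form $(xzx^{-1})(yz^{-1}y^{-1})$ with $x,y\in P$.

*Proof.* The conclusion passes to direct products, so consider one alternating factor.

The permutation $z$ has an even number of cycles of even length. Pairing these, we partition the domain into $z$-invariant sets of size at most $2N$, on each of which $z$ is even. Combine these sets greedily into blocks of size at least $d$, and merge any remainder into the last block. All blocks then have size between $d$ and $2d+2N$, and $z$ lies in the product of their alternating groups.

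It thus suffices to treat $P=\mathrm{Alt}(k)$ with $d\le k\le2d+2N$, and we may assume $z\neq1$. Consider the set of $m$-th powers and the set of elements $(xzx^{-1})(yz^{-1}y^{-1})$. Both are conjugation-invariant and contain $1$. Both contain a nontrivial element: the first because $P$ contains a cycle of length $d$ or $d-1$, and the second because $z$ is not central.

By simplicity, each set generates $P$. As $|P|\le c$, every element of $P$ is a product of exactly $c$ members of either set. ∎

### Central elements in quotients

Let $e\ge2$ divide $(n+2)!$, and let $\zeta$ be a central element of $T_n$ of order $e$. The finitely supported functions $\Lambda_n\to\langle\zeta\rangle$ whose values have product $1$ form a normal subgroup of $\Delta_{n+1}$. Let $G_{n,e}$ be the quotient by this subgroup. It is a quotient of $G$.

The function equal to $\zeta$ at one coordinate and trivial elsewhere maps to a central element $\bar z\in G_{n,e}$ of order $e$. Choose a preimage $z\in G$ of this function. Then $z\in K_n$, so $z$ has finite order.

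### Proof of (a)

Let $H\le G$ have finite index. Choose $n$ with $K_n\le H$, and take $\bar z$ and $z$ as above with $e=2$.

The function on $G_{n,2}$ equal to $1$ at the identity, $-1$ at $\bar z$, and $0$ elsewhere is a trace. Pulling back and restricting gives a trace $\tau$ on $H$ with $\tau(z)=-1$.

Let $\pi$ be a finite-dimensional unitary representation of $H$. Any two conjugates of $\pi(z)$ are at distance at most $2\|\pi(z)+1\|_2$. By Lemma 4 we may apply Lemma 5 to $\pi(K_n)$, with $d=5$, $m=1$ and $N$ the order of $z$. This gives
$$\|\pi(z)-1\|_2\le2c^2\,\|\pi(z)+1\|_2,$$
with $c$ independent of $\pi$.

If the normalized traces of $\pi_j(z)$ tended to $-1$, the left side would tend to $2$ and the right side to $0$. So $\tau$ is not a limit of finite-dimensional traces. By (F4), $H$ is not HS-stable.

### Proof of (b)

Let $H<G$ be a proper subgroup of finite index, with $K_n\le H$. Then $H$ is the full preimage of a proper subgroup $\bar H<\Lambda_n$. Let $M$ be the preimage in $G$ of $T_n^{(\bar H)}\le\Delta_{n+1}$. Then $M\le K_n$, and $M$ is normal in $H$.

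Choose $x\in M$ mapping to a nontrivial function supported at $1$, and choose $g\in G\setminus H$. The image of $gxg^{-1}$ is supported at a point outside $\bar H$, so $gxg^{-1}\in K_n\setminus M$.

By Lemma 4(2), $x$ and $gxg^{-1}$ have equally many fixed points in every finite $H$-set. Hence the point mass at $M$ is not co-sofic in $H$. By (F1), $H$ is not P-stable.

### Proof of (c)

Let $E$ be a nontrivial finite quotient of $H$, and put $m=|E|$. Let $a\in E$ have order $e\ge2$. Take $n=m$, and take $\bar z\in G_{n,e}$ and $z\in K_n$ as above.

Let $\mu$ be the uniform measure on the finitely many conjugates of $\langle(\bar z,a)\rangle$ in the amenable group $G_{n,e}\times E$. Each of these subgroups contains an element of $\{\bar z\}\times E$, and none contains $(\bar z,1)$.

Suppose $G\times H$ is P-stable. By (F2), there are finite $(G\times H)$-sets $X_j$ with $\mu_{X_j}\to\mu$. The kernel of $H\to E$ is finitely generated and normal, so its fixed points form an invariant subset of $X_j$ of proportion tending to $1$. Restricting to this subset, we may assume that $X_j$ is a $(G\times E)$-set.

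For $g\in G$, put
$$\alpha_j(g)=\frac{|\{x\in X_j:gx\ne x\}|}{|X_j|},\qquad \beta_j(g)=\frac{|\{x\in X_j:gx\notin Ex\}|}{|X_j|}.$$
By the choice of $\mu$, we have $\alpha_j(z)\to1$ and $\beta_j(z)\to0$.

Since the actions of $G$ and $E$ commute, both functions are subadditive and invariant under inversion and conjugation. Moreover, if $ux=bx$ with $u\in G$ and $b\in E$, then $u^mx=b^mx=x$. Thus $\alpha_j(u^m)\le\beta_j(u)$.

By Lemma 4, we may apply Lemma 5 to the image of $K_n$ in $\mathrm{Sym}(X_j)$, with $d=n+5$ and $N$ the order of $z$. This gives
$$\alpha_j(z)\le\sum_{i=1}^c\beta_j(u_i)\le2c^2\beta_j(z),$$
with $c$ independent of $j$. This is a contradiction, and Theorem A is proved. ∎

## 8. Proof of Theorem B

Here too we control the finite quotients independently of the local structure, now through the periodic points of a subshift.

Let $A=\mathrm{Alt}(5)$, and let $\Omega$ be a two-sided subshift over a finite alphabet, with shift $t$. Let $L$ be the locally finite group of continuous functions $\Omega\to A$. Put
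$$\Gamma_\Omega=L\rtimes\langle t\rangle,\qquad (tgt^{-1})(\omega)=g(t^{-1}\omega).$$
This group is generated by $t$ and the finitely many functions depending only on $\omega_0$. Indeed, since $A$ is perfect, commutators of translates of these functions produce the copy of $A$ supported on any cylinder set.

### A stability criterion

**Proposition 6.** Suppose that, for arbitrarily large $p$, every word of length $p-1$ occurring in $\Omega$ occurs in a point of $\Omega$ fixed by $t^p$. Then $\Gamma_\Omega$ is HS-stable.

*Proof.* We verify (F4) for a character $\tau$.

**Case 1: $\tau$ vanishes off $L$.** We periodize and induce, as in [LV, ES]. For $p$ as in the hypothesis and $\omega\in\Omega$, choose a $t^p$-fixed point $\phi(\omega)\in\Omega$ that agrees with $\omega$ on the coordinates $1,\dots,p-1$ and depends only on them.

Then $r(g)=g\circ\phi$ is an endomorphism of $L$ with finite image. It fixes every function depending only on those coordinates, and $r(t^pgt^{-p})=r(g)$. So it extends to a homomorphism $r:L\rtimes\langle t^p\rangle\to r(L)$ killing $t^p$.

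The trace $\tau\circ r$ factors through a finite group. Its normalized induction $\tau_p$ to $\Gamma_\Omega$ is therefore a convex combination of finite-dimensional traces, and hence a limit of such traces. For $g\in L$,
$$\tau_p(g)=\frac1p\sum_{i\bmod p}\tau\big(r(t^igt^{-i})\big),\qquad \tau_p(gt^k)=0\ \text{ if }p\nmid k .$$
For fixed $g$, all but boundedly many terms of the sum equal $\tau(g)$. Thus $\tau_p\to\tau$.

**Case 2: $\tau(x)\ne0$ for some $x\in Lt^k$ with $k\ne0$.** Choose $m$ with $2^{-m}<|\tau(x)|$. The points whose $t^k$-orbit has fewer than $2m$ elements form a finite invariant set $\Omega_0$. Let $K$ be the normal subgroup of functions trivial on $\Omega_0$.

We show that $\tau$ factors through the virtually cyclic group $\Gamma_\Omega/K$. This suffices, because characters of virtually abelian groups are finite-dimensional.

Work in the finite factor generated by the GNS representation of $\tau$. For $S\le L$, let $p_S$ be the projection onto the $S$-fixed vectors. The projection $p_K$ is central, so it equals $0$ or $1$. If it equals $1$, we are done. Suppose $p_K=0$.

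Cover $\Omega\setminus\Omega_0$ by clopen sets $W_1,W_2,\dots$ of $\Omega$, disjoint from $\Omega_0$, such that for each $j$ the sets $t^{ik}W_j$ with $0\le i<2m$ are pairwise disjoint. Let $L_j$ be the group of functions supported in $W_j$. These groups are normal in $L$, and by compactness they generate $K$. Hence the projections
$$q_j=(1-p_{L_j})\prod_{i<j}p_{L_i}$$
sum to $1$. They lie in the centre $\mathcal Z$ of the von Neumann algebra generated by $L$.

Fix $j$. Conjugation by $x$ preserves $\mathcal Z$, and every projection $q\in\mathcal Z$ satisfies $\tau(qx)=\tau(qxq)=\tau(q\,(xqx^{-1})\,x)$. Iterating gives
$$\tau(q_jx)=\tau(q'x),\qquad\text{where } q'=\prod_{i=0}^{2m-1}x^iq_jx^{-i}\le q_j .$$

Let $S\le L_j$ consist of the functions constant on each piece of a finite clopen partition of $W_j$. The groups $S_i=x^iSx^{-i}$, for $0\le i<2m$, have disjoint supports and so commute. Averaging over conjugation by $S_0S_2\cdots S_{2m-2}$ gives
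$$\tau(q'x)=\tau(q'E_0E_2\cdots E_{2m-2}\,x),\qquad E_i=\frac1{|S|}\sum_{b\in S_i}b\,(xb^{-1}x^{-1}).$$

Identify $S_{i+1}$ with $S_i$ through $x$. In an irreducible representation $\rho\otimes\rho'$ of $S_i\times S_{i+1}$, Schur orthogonality shows that $E_i$ is zero if $\rho'\not\cong\rho$, and is the tensor flip divided by $\dim\rho$ if $\rho'=\rho$. Since $S$ is perfect, every nontrivial $\rho$ has dimension at least $2$. In operator norm, therefore, $\|E_i\|\le1$ and $\|(1-p_{S_i})E_i\|\le\frac12$.

Put $e_S=\prod_{i\text{ even}}(1-p_{S_i})$. Factors with different even indices commute, so
$$|\tau(q'x)|\le2^{-m}\tau(q')+\tau\big(q'(1-e_S)\big).$$
Refine the partition so that $S$ increases to $L_j$. Then $e_S$ increases to $\prod_{i\text{ even}}x^i(1-p_{L_j})x^{-i}\ge q'$, so the last term tends to $0$.

Thus $|\tau(q_jx)|\le2^{-m}\tau(q_j)$. Summing over $j$ gives $|\tau(x)|\le2^{-m}$, a contradiction. ∎

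**Lemma 7.** Let $H=L\rtimes J$ be finitely generated, where $J$ acts on $\Omega$ by homeomorphisms. For every finite-dimensional unitary representation $\pi$ of $H$, there is a finite $J$-invariant set $Y\subseteq\Omega$ such that $\pi|_L$ factors through the restriction map $L\to A^Y$.

*Proof.* By (F6), $M=L\cap\ker\pi$ has finite index in $L$. Let $Y$ be the $J$-invariant set of points at which all elements of $M$ are trivial. The finite group $L/M$ maps onto $A^{Y'}$ for every finite $Y'\subseteq Y$, so $Y$ is finite.

If $\omega\notin Y$, some $g\in M$ is a nontrivial constant on a clopen neighbourhood $W$ of $\omega$. Take commutators of $g$ with constants supported on clopen subsets of $W$. Since $A$ is nonabelian simple, this shows that $M$ contains every function supported in $W$. By compactness, $M$ contains every function trivial on $Y$. ∎

### The example

Let $\Omega=\Omega_1\sqcup\Omega_2$, where:

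- $\Omega_1\subseteq\{0,1\}^{\mathbb Z}$ consists of the indicator functions of the empty set, of singletons, and of cosets $j+3^n\mathbb Z$ with $n\ge0$;
- $\Omega_2\subseteq\{\circ,\bullet,+,-\}^{\mathbb Z}$ consists of the sequences having a sign between any two occurrences of $\bullet$.

Both are subshifts, and the hypothesis of Proposition 6 holds for $p=3^n$. A word of length $p-1$ in $\Omega_1$ either comes from a point of period dividing $p$, or contains at most one $1$ and so occurs in $1_{p\mathbb Z}$. A word $u$ of length $p-1$ in $\Omega_2$ occurs in the periodic repetition of $u+$.

Hence $\Gamma=\Gamma_\Omega$ is HS-stable. Fix a nontrivial commutator $a=[b,c]$ in $A$.

**The subgroup.** Let $H=L\rtimes\langle t^2\rangle$. Let $g\in L$ equal $a$ on $\{\omega\in\Omega_1:\omega_0=1\}$, and $1$ elsewhere.

Given a finite-dimensional unitary representation $\pi$ of $H$, take $Y$ as in Lemma 7. Its points are periodic, and those in $\Omega_1$ have period a power of $3$. So $g$ and $t^{3^n}gt^{-3^n}$ agree on $Y$ for large $n$. Since $3^n$ is odd, the latter element is conjugate in $H$ to $tgt^{-1}$. Every finite-dimensional trace of $H$ therefore takes equal values at $g$ and $tgt^{-1}$.

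The functions that are trivial at all points $1_{\{j\}}$ with $j$ even form a normal subgroup of $H$. It contains $tgt^{-1}$ but not $g$. Its indicator function is a trace separating these two elements. By (F4), $H$ is not HS-stable.

**The overgroup.** Let $\sigma$ be the involution of $\Omega$ that exchanges the letters $+$ and $-$, and put $\tilde\Gamma=L\rtimes(\langle t\rangle\times\langle\sigma\rangle)$. Now let $g\in L$ equal $a$ on $W=\{\omega\in\Omega_2:\omega_0=\bullet\}$, and $1$ elsewhere.

Restriction to the fixed set of $\sigma$ defines a homomorphism $\tilde\Gamma\to\Gamma_{\mathrm{Fix}(\sigma)}$ killing $\sigma$. It does not kill $g$, because the sequence with $\bullet$ at $0$ and $\circ$ elsewhere is fixed by $\sigma$. The indicator function of its kernel is a trace $\tau$ with $\tau(\sigma)=1$ and $\tau(g)=0$.

Let $\pi$ be a finite-dimensional unitary representation of $\tilde\Gamma$, with $Y$ as in Lemma 7. Every periodic point of $W$ contains a sign, so $\sigma$ acts freely on $Y\cap W$. Write $Y\cap W=Y'\sqcup\sigma Y'$. Let $a',b',c'\in A^Y$ equal $a,b,c$ respectively on $Y'$, and $1$ elsewhere.

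The representation $\pi$ factors through $A^Y\rtimes(\langle t\rangle\times\langle\sigma\rangle)$. In that group,
$$a'=[[b',\sigma],c'],\qquad g|_Y=a'\cdot\sigma a'\sigma^{-1},$$
with the convention $[u,v]=uvu^{-1}v^{-1}$. For unitaries, $\|[u,v]-1\|_2\le2\min(\|u-1\|_2,\|v-1\|_2)$. Hence
$$\|\pi(g)-1\|_2\le8\,\|\pi(\sigma)-1\|_2 .$$

So a limit of finite-dimensional traces that equals $1$ at $\sigma$ also equals $1$ at $g$, and $\tau$ is not such a limit. By (F4), $\tilde\Gamma$ is not HS-stable. This proves Theorem B. ∎

## References

- [AL] N. Atar, A. Levit, *Invariant random subgroups of the finitary special linear group over a finite field*, arXiv:2611.03960.
- [AP] G. Arzhantseva, L. Păunescu, *Constraint stability in permutations and action traces*, arXiv:2304.07656.
- [BLT] O. Becker, A. Lubotzky, A. Thom, *Stability and invariant random subgroups*, Duke Math. J. 168 (2019), 2207–2234.
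- [Br] H. Bradford, *Groups with arbitrarily poor permutation stability*, arXiv:2604.14903.
- [BS] R. Bieri, R. Strebel, *Almost finitely presented soluble groups*, Comment. Math. Helv. 53 (1978).
- [DLV] A. Dogon, A. Levit, I. Vigdorovich, *Characters of diagonal products and Hilbert–Schmidt stability*, arXiv:2407.11608.
- [DM] J. D. Dixon, B. Mortimer, *Permutation Groups*, Graduate Texts in Mathematics 163, Springer, 1996.
- [E] C. Eckhardt, *Residually finite amenable groups that are not Hilbert–Schmidt stable*, preprint, 2025.
- [ES] C. Eckhardt, T. Shulman, *On amenable Hilbert–Schmidt stable groups*, J. Funct. Anal. 285 (2023); arXiv:2207.01089.
- [HS] D. Hadwin, T. Shulman, *Stability of group relations under small Hilbert–Schmidt perturbations*, J. Funct. Anal. 275 (2018), 761–792.
- [I] A. Ioana, *Stability for product groups and property (τ)*, arXiv:1909.00282.
- [IS] A. Ioana, P. Spaas, *II₁ factors with exotic central sequence algebras*, J. Inst. Math. Jussieu 20 (2021).
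- [LaLe] N. Lazarovich, A. Levit, *Virtually free groups are stable in permutations*, arXiv:2103.05583.
- [LeLu] A. Levit, A. Lubotzky, *Uncountably many permutation stable groups*, Israel J. Math. 251 (2022), 657–678.
- [LV] A. Levit, I. Vigdorovich, *Characters of solvable groups, Hilbert–Schmidt stability and dense periodic measures*, arXiv:2206.02268.
- [NN] B. H. Neumann, H. Neumann, *Embedding theorems for groups*, J. London Math. Soc. 34 (1959).
- [OOS] A. Olshanskii, D. Osin, M. Sapir, *Lacunary hyperbolic groups*, Geom. Topol. 13 (2009).
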